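\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lm}{{\triangleleft}}
\newcommand{\rmk}{{\triangleright}}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{On the Diophantine problem for regular branch groups}
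\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Hilbert's tenth problem has a negative solution in every finitely generated regular branch group, and in particular in the first Grigorchuk group.
In fact, there is a fixed word $w(x)$, in one unknown and with coefficients in the group, for which no algorithm decides whether $w(x)=g$ has a solution.
The same holds for all GGS-groups and for the Basilica group, and a version for systems in one unknown holds for the three Thompson groups.
We also obtain an equation over the Grigorchuk group which is solvable in every finite quotient, but not in the group itself.
\end{abstract}

\maketitle

\section{Introduction}

The best known groups acting on rooted trees, such as the first Grigorchuk group \cite{Gri80} and the Gupta--Sidki groups \cite{GS}, have good algorithmic properties.
A long element splits into shorter sections, and many questions can then be decided by induction.
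In this paper we show that no method of this or any other kind can decide general equations.

Let $G$ be a finitely generated group.
An equation over $G$ is an equality between words in some unknowns and in the generators of $G$.
The \emph{Diophantine problem}, or Hilbert's tenth problem for $G$, asks for an algorithm which decides whether a finite system of equations has a solution in $G$.
There is such an algorithm for free groups \cite{Mak} and for hyperbolic groups \cite{DG}, but not for non-abelian free metabelian groups \cite{Rom}.

For the classical branch groups, the known results on equations are positive.
Wilson and Zalesskii \cite{WZ} proved that the Gupta--Sidki groups are conjugacy separable, and Leonov \cite{Leo} and Rozhkov \cite{Roz} solved the conjugacy problem in the Grigorchuk group.
Lysenok, Miasnikov and Ushakov \cite{LMU} then gave an algorithm for all quadratic equations over that group.
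To the best of our knowledge, its Diophantine problem has remained open.
There are automaton groups \cite{SV} and branch groups \cite{BS} with unsolvable conjugacy problem, but these groups were designed for that purpose.
Kharlampovich's theorem on the universal theory of finite nilpotent groups \cite{Kha} is also related, since the Grigorchuk group contains all finite $2$-groups, but it depends in an essential way on inequations.

Let $T$ be the rooted tree of finite words over a finite alphabet $X$ with $|X|\ge 2$, and let $\partial T$ be its boundary, the Cantor set of infinite words.
For a vertex $v$ and $g\in\Homeo(\partial T)$, we write $v*g$ for the homeomorphism which sends $v\xi$ to $v\xi^g$ and fixes the words that do not begin with $v$.
We call a subgroup $K$ of $\Homeo(\partial T)$ \emph{branching} if $K\ne 1$ and $x*K\le K$ for all $x\in X$.
A regular branch group is a subgroup of $\Aut T$ which has, by definition, a branching subgroup of finite index, and this is the only property of such groups that we use.
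The Grigorchuk group is regular branch \cite{Gri00}, and so are the GGS-groups with non-constant defining vector \cite{FZ}, which include the Gupta--Sidki groups.

\begin{thmA}
Let $G$ be a finitely generated regular branch group.
Then there is a word $w(x)$, in one unknown and with coefficients in $G$, such that no algorithm decides, given $g\in G$, whether $w(x)=g$ has a solution in $G$.
In particular, the Diophantine problem for $G$ is undecidable.
\end{thmA}

Here and below, elements of a finitely generated group are given as words in its generators.
Theorem A is a consequence of the following more precise result.

\begin{thmB}
Let $K\le\Homeo(\partial T)$ be a finitely generated branching group, and let $I$ and $J$ be disjoint recursively enumerable subsets of $\N$.
Then there are words $w_1(x),\dots,w_\ell(x)$ with coefficients in $K$, and elements $g_{1,n},\dots,g_{\ell,n}\in K$ computable from $n$, such that the system
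\[
w_1(x)=g_{1,n},\quad\dots,\quad w_\ell(x)=g_{\ell,n}
\]
has a solution in $K$ if $n\in I$, and has no solution in $\Homeo(\partial T)$ if $n\in J$.
If $K\le\Aut T$, then the same holds with $\ell=1$ and with $\Aut T$ in place of $\Homeo(\partial T)$.
\end{thmB}

Since $I$ and $J$ may be taken to be recursively inseparable, undecidability follows for all overgroups of $K$ at once.
For instance, Thompson's group $\mathsf F$ is branching in its action on the binary Cantor set.
Hence systems in one unknown are undecidable in each of Thompson's groups $\mathsf F\le\mathsf T\le\mathsf V$.
For $\mathsf F$, the undecidability of the Diophantine problem is due to Elliott and Levine \cite{EL}.

Our starting point is the argument by which Fern\'andez-Alcober, Garrido and Uria-Albizuri \cite[Theorem 2.7]{FGU} proved the congruence subgroup property for GGS-groups.
They take an element with sections $(a,*,\dots,*)$, of which only the first is under control, and erase the others by forming a commutator with $(g,1,\dots,1)$.
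We apply this to an unknown.
It turns any system of equations between sections into a system in a single unknown.
This saving of unknowns lets us write down a finite system which forces certain sections of a solution to be solutions again, and so controls arbitrarily deep levels of the tree.
Such self-reference is in the spirit of Kleene's recursion theorem and of the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}.
We also borrow two standard devices: the description of subtrees by centralizers (see \cite{Wil}), and the passage from a binary tree to a grid by equality constraints between subtrees (see \cite[Chapter 4]{TATA}).

The GGS-group with constant defining vector is not a branch group \cite[Theorem C]{FGU}.
Nevertheless, a variant of the subdirect product argument of \cite{FGU} produces a finitely generated branching subgroup in it, and also in the Basilica group.

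\begin{thmC}
The conclusion of Theorem A holds for every GGS-group and for the Basilica group.
\end{thmC}

Finally, the congruence subgroup property shows that conjugacy separability does not extend to a local--global principle for equations in one unknown.

\begin{thmD}
Let $G$ be the first Grigorchuk group or a GGS-group with non-constant defining vector.
Then some equation in one unknown over $G$ has a solution in every finite quotient of $G$, but none in $G$.
Moreover, no algorithm decides whether an equation in one unknown has a solution in every finite quotient of $G$.
\end{thmD}

Section \ref{sec:equations} describes the conditions on sections that can be expressed by equations, and Section \ref{sec:self} constructs the self-reproducing system.
We use it in Section \ref{sec:turing} to obtain Theorems B and A.
Theorems C and D are deduced in Section \ref{sec:ggs}.

\section{Equations over branching groups}\label{sec:equations}

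We first fix some notation.
Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$.
We put $W=\Homeo(\partial T)$, and denote by $U_v$ the set of infinite words beginning with the vertex $v$.
If $g\in W$ maps $U_v$ onto itself, its \emph{section} $g_v\in W$ is defined by $(v\xi)^g=v\xi^{g_v}$.
The map $g\mapsto g_v$ is a homomorphism on the stabilizer of $U_v$, and for $g$ in this stabilizer and $h\in W$ we have
\begin{equation}\label{eq:erase}
(v*h)^g=v*h^{g_v},
\qquad
[g,v*h]=v*[g_v,h].
\end{equation}

Until the end of Section \ref{sec:turing}, $K\le W$ is a branching group generated by the tuple $\va=(a_1,\dots,a_r)$, with $a_1\ne 1$.
Bold letters stand for $r$-tuples, operations on them are performed entrywise, and $\one=(1,\dots,1)$.
Note that $v*K\le K$ for every vertex $v$.
Once words for the finitely many elements $x*a_i$ with $x\in X$ have been fixed, a word for $v*k$ can be computed from a word for $k\in K$.

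\begin{defi}
A subset of $W^n$, or a condition on $n$ elements of $W$, is \emph{algebraic} if it is defined by finitely many equations in $n$ unknowns with coefficients in $K$.
\end{defi}

We stress that no auxiliary unknowns are allowed.
Algebraic conditions are closed under finite conjunctions and under substitution of words for the unknowns.

\begin{lem}\label{lem:basic}
The following hold:
\begin{enumerate}
\item An element of $W$ centralizes $v*K$ if and only if it fixes $U_v$ pointwise. In particular, $C_W(K)=1$.
\item The stabilizer of $U_v$ in $W$ is algebraic.
\item For every $m\ge 1$, there are a vertex $v$ and $k_1,\dots,k_m\in K$ such that the sets $U_v^{k_1},\dots,U_v^{k_m}$ are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $g$ moves a point of $U_v$, then $U_u^g\cap U_u=\emptyset$ for some $U_u\subseteq U_v$, and $g$ does not commute with $u*a_1\in v*K$.
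The converse is clear.

(ii) Let $u\ne v$ be a vertex on the same level as $v$.
By (i), $(v*K)^g$ commutes with $u*K$ if and only if $v*K$ fixes $U_u^{g^{-1}}$ pointwise.
Since $v*K$ moves a point in every non-empty open subset of $U_v$, this means that $U_v^g\cap U_u=\emptyset$.
Thus the equations $[(v*a_i)^g,u*a_j]=1$, for all such $u$ and all $i,j$, say that $U_v^g\subseteq U_v$.
It remains to add the same equations for $g^{-1}$.

(iii) The case $m=1$ is trivial.
Choose $u$ with $U_u^{a_1}\cap U_u=\emptyset$.
If $m$ elements $k_i$ work for $v$, then the $2m$ elements $u*k_i$ and $(u*k_i)a_1$ work for $uv$.
\end{proof}

Let $m$ be an integer, to be specified later, and fix $v$ and $k_1,\dots,k_m$ as in (iii).
Let $P$ be the subgroup of $W$ that stabilizes each of the sets $U_v^{k_i}$.
The \emph{components} of $g\in P$ are the elements
\[
g[i]=(k_i g k_i^{-1})_v\in W,
\qquad i=1,\dots,m,
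\]
and each map $g\mapsto g[i]$ is a homomorphism from $P$ to $W$.
In the other direction, we put $\sigma_i(h)=(v*h)^{k_i}$ and, for $s\le m$,
\[
\sigma(h_1,\dots,h_s)=\sigma_1(h_1)\cdots\sigma_s(h_s).
\]
The factors have disjoint supports, so $\sigma\colon W^s\to P$ is a homomorphism.
It maps $K^s$ into $K$, and the components of $\sigma(h_1,\dots,h_s)$ are $h_1,\dots,h_s,1,\dots,1$.
By \eqref{eq:erase},
\begin{equation}\label{eq:conj}
\sigma_i(h)^g=\sigma_i(h^{g[i]})
\qquad\text{for all $g\in P$ and $h\in W$.}
\end{equation}

The next lemma is where commutators erase the uncontrolled sections.

\begin{lem}\label{lem:lift}
If $Z\subseteq W^{nm}$ is algebraic, then so is the set of all $(g_1,\dots,g_n)\in P^n$ whose tuple of components $(g_j[i])_{i,j}$ lies in $Z$.
\end{lem}

\begin{proof}
An element $g$ lies in $P$ if and only if every $k_igk_i^{-1}$ stabilizes $U_v$.
Hence $P^n$ is algebraic, by Lemma \ref{lem:basic}.
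Let $u((y_{ij}),\va)=1$ be one of the equations defining $Z$, and let $g_1,\dots,g_n\in P$.
The element
\[
\tilde u=u\big((k_ig_jk_i^{-1}),\,v*\va\big)
\]
is a word in $g_1,\dots,g_n$ with coefficients in $K$.
It stabilizes $U_v$, and its section at $v$ is $u((g_j[i]),\va)$.
By \eqref{eq:erase} and since $C_W(K)=1$, this section is trivial if and only if $[\tilde u,v*a_l]=1$ for $l=1,\dots,r$.
\end{proof}

We shall also need to switch equations on and off.
Given an algebraic condition $Z$, defined by equations $u=1$, and a tuple of unknowns $\vf=(f_1,\dots,f_r)$, we write
\[
\vf\Rightarrow Z
\]
for the algebraic condition defined by all the equations $[u,f_j]=1$.
It is equivalent to $Z$ when $\vf=\va$, and it always holds when $\vf=\one$.
Its meaning for other values of $\vf$ will play no role.

\section{A self-reproducing system}\label{sec:self}

By repeated use of Lemma \ref{lem:lift}, an algebraic condition can be imposed on $x$, on $x[1]$ and $x[2]$, on their first two components, and so on, down to any fixed depth.
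The aim of this section is to do so with no bound on the depth.

Assume that $m\ge d$, where $d=5r+6$.
For $x\in P$ we put
\[
\vf(x)=(x[3],\dots,x[r+2]),
\]
and we say that $x$ is \emph{on} if $\vf(x)=\va$, and \emph{off} if $\vf(x)=\one$.

\begin{prop}\label{prop:self}
Let $A\subseteq P$ be algebraic.
Then there is an algebraic set $S\subseteq W^{r+3}$ such that the projections $D_W$ of $S$ and $D_K$ of $S\cap K^{r+3}$ to the first coordinate have the following properties:
\begin{enumerate}
\item If $x\in D_W$ then $x\in A$. If in addition $x$ is on, then $x[1],x[2]\in D_W$.
\item Let $x\in A\cap K$ with $x[1],x[2]\in K$. If $x$ is off, or if $x$ is on and $x[1],x[2]\in D_K$, then $x\in D_K$.
\end{enumerate}
\end{prop}

\begin{proof}
We denote the unknowns by $x$, $y$, $z$ and $\vc$.
For $(x,z,\vc)\in P^{r+2}$, consider the list
\[
\rho(x,z,\vc)=
\big(x[1],x[2],\vf(x),\,z[1],z[2],z[3],z[4],\,\vc[1],\vc[2],\vc[3],\vc[4]\big)\in W^{d}.
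\]
By Lemma \ref{lem:lift}, the set
\[
B=\{(x,y,z,\vc)\in P^{r+3}\mid x\in A,\ (y[1],\dots,y[d])=\rho(x,z,\vc)\}
\]
is algebraic.
Next, let $C\subseteq W^d$ be the algebraic set of all tuples
\begin{equation}\label{eq:names}
(x_1,x_2,\vf,\,z_1,z_2,y_1,y_2,\,\vc_1,\vc_2,\vc_3,\vc_4)
\end{equation}
which satisfy
\[
\vc_3=\vc_4=\vf
\qquad\text{and}\qquad
\vf\Rightarrow\big((x_i,y_i,z_i,\vc_i)\in B\big)\quad\text{for $i=1,2$.}
\]
By Lemma \ref{lem:lift} again, there is a finite tuple $E$ of words in the free group of rank $r+1$ such that, for all $y\in W$,
\begin{equation}\label{eq:E}
E(y,\va)=1
\quad\Longleftrightarrow\quad
y\in P\ \text{ and }\ (y[1],\dots,y[d])\in C.
\end{equation}
We define $S$ by the three conditions
\[
(x,y,z,\vc)\in B,
\qquad
E(y,\va)=1,
\qquad
E(z,\vc)=1.
\]
The last of these has no coefficients, and is therefore inherited by components.

(i) Let $(x,y,z,\vc)\in S$.
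Then $x\in A$ by the definition of $B$, and $\rho(x,z,\vc)\in C$ by \eqref{eq:E}.
Name the entries of $\rho(x,z,\vc)$ as in \eqref{eq:names}, and suppose that $x$ is on.
Then $\vc_3=\vc_4=\vf=\va$, and so $(x_i,y_i,z_i,\vc_i)\in B$ for $i=1,2$.
Taking components $i+2$ and $i$ in $E(z,\vc)=1$, we get
\[
E(y_i,\va)=1
\qquad\text{and}\qquad
E(z_i,\vc_i)=1.
\]
Hence $(x_i,y_i,z_i,\vc_i)\in S$, and $x[i]=x_i\in D_W$.

(ii) Put $\vf=\vf(x)$ and $x_i=x[i]$.
If $x$ is on, choose $(x_i,y_i,z_i,\vc_i)\in S\cap K^{r+3}$ for $i=1,2$.
If $x$ is off, put $y_i=z_i=1$ and $\vc_i=\one$.
In both cases $E(z_i,\vc_i)=1$ and $E(y_i,\vf)=1$.
Now define
\[
z=\sigma(z_1,z_2,y_1,y_2),
\qquad
\vc=\sigma(\vc_1,\vc_2,\vf,\vf),
\qquad
y=\sigma(\rho(x,z,\vc)).
\]
All these elements lie in $K$, and $(x,y,z,\vc)\in B$.
The list $\rho(x,z,\vc)$ is the tuple \eqref{eq:names} with $\vc_3=\vc_4=\vf$, and it belongs to $C$ in both cases.
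Thus $E(y,\va)=1$, by \eqref{eq:E}.
Since $\sigma$ is a homomorphism,
\[
E(z,\vc)=\sigma\big(E(z_1,\vc_1),E(z_2,\vc_2),E(y_1,\vf),E(y_2,\vf)\big)=1.
\]
Therefore $(x,y,z,\vc)\in S$, and $x\in D_K$.
\end{proof}

\section{Undecidability}\label{sec:turing}

We now choose the set $A$ so that it checks a computation, and derive Theorems B and A.
Fix disjoint recursively enumerable sets $I,J\subseteq\N$.
The following lemma puts the usual space-time diagram of a Turing machine into a convenient shape.
By a pair in a row we always mean a pair of adjacent entries.

\begin{lem}\label{lem:rows}
There exist a finite set $Q$ containing three markers $\lm_0,\lm_1,\rmk$, a map $\phi\colon Q^2\to Q$ whose values are never markers, and two subsets of $Q^2$, whose members we call \emph{running} and \emph{rejecting} pairs, with the following property.
Given $n\in\N$, put $\lambda_t=\lm_1$ for $t\le 2n$ and $\lambda_t=\lm_0$ for $t>2n$.
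Let row $1$ be $(\lambda_1,\rmk)$ and, if row $t$ is $(q_0,\dots,q_t)$, let row $t+1$ be
\[
\big(\lambda_{t+1},\phi(q_0,q_1),\dots,\phi(q_{t-1},q_t),\rmk\big).
\]
\begin{enumerate}
\item If $n\in I$, then no row has a rejecting pair, and some row has no running pair.
\item If $n\in J$, then every row has a running pair, and some row has a rejecting pair.
\end{enumerate}
\end{lem}

\begin{proof}
Take a deterministic Turing machine with tape cells indexed by $\Z$ which accepts all $n\in I$ and rejects all $n\in J$.
It starts on cell $0$, with the symbol $1$ in the cells $-n,\dots,-1$ and the blank symbol $0$ elsewhere, and its configuration stays constant once it has halted.
Let $\Delta$ be the set of possible contents of a cell, that is, tape symbols with or without a state of the head.
Let $\delta\colon\Delta^3\to\Delta$ give the next content of the middle one of three adjacent cells.

Put $Q=\Delta\sqcup\Delta^2\sqcup\{\lm_0,\lm_1,\rmk\}$.
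For $\epsilon\in\{0,1\}$, let $\phi(\lm_\epsilon,\rmk)$ be the initial content of cell $0$, and for $p,q,q'\in\Delta$ put
\begin{align*}
\phi(\lm_\epsilon,q)&=(\epsilon,q), & \phi(\lm_\epsilon,(p,q))&=\delta(0,p,q),\\
\phi(p,q)&=(p,q), & \phi((p,q),(q,q'))&=\delta(p,q,q'),\\
\phi(p,\rmk)&=(p,0), & \phi((p,q),\rmk)&=\delta(p,q,0).
\end{align*}
The remaining values of $\phi$ are $0$.
At time $j$ the head is in one of the cells $-j,\dots,j$, the other cells have their initial contents, and a cell without the head has no influence on its neighbours.
It follows by induction that, between the markers, row $2j+2$ lists the contents of the cells $-j,\dots,j$ at time $j$, and row $2j+3$ lists the contents of adjacent pairs among the cells $-j-1,\dots,j+1$ at that time.

Call a pair running if it is $(\lm_\epsilon,\rmk)$ or if it involves a state other than the accepting one, and rejecting if it involves the rejecting state.
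Then (i) and (ii) hold.
\end{proof}

From now on, $m=\max\{5r+6,\ r(|Q|+1)+3\}$.
For each $q\in Q$ we reserve $r$ indices between $r+3$ and $m-1$, these blocks being pairwise disjoint, and we write $\vf_q(g)$ for the corresponding tuple of components of $g\in P$.
We use two conditions, both of which are algebraic by Lemma \ref{lem:lift}.
\begin{itemize}
\item An element $g$ \emph{has label} $q$ if $g\in P$, $\vf_q(g)=\va$, and $\vf_p(g)=\one$ for all $p\ne q$.
\item An element $g$ \emph{reads} $e$ if $g,e\in P$,
\[
g[m]=e[1],\qquad \vf_{\lm_1}(g)=\vf(e),\qquad \vf_{\lm_0}(g)\,\vf(e)=\va,
\]
and $\vf_p(g)=\one$ for all $p\ne\lm_0,\lm_1$.
\end{itemize}

The input $n$ is encoded by elements $e_t=e_t(n)$ of $K$, where $e_t=1$ for $t>2n$ and $e_t=\sigma(e_{t+1},1,\va)$ for $1\le t\le 2n$.
They are computable from $n$, and for all $t\ge 1$,
\begin{equation}\label{eq:reads}
\text{$g$ reads $e_t$}
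\quad\Longleftrightarrow\quad
\text{$g$ has label $\lambda_t$ and $g[m]=e_{t+1}$.}
\end{equation}

Two adjacent entries of a row will be represented by a pair $(g,h)\in P^2$.
For $p,q\in Q$, let $R_{p,q}$ be the conjunction of the following algebraic conditions on the components of $g$ and $h$:
\begin{itemize}
\item $g[2]$ has label $\phi(p,q)$;
\item $g[1]$ reads $g[m]$, if $p\in\{\lm_0,\lm_1\}$;
\item $h[2]$ has label $\rmk$, if $q=\rmk$;
\item $\vf(g)=\va$, if $(p,q)$ is running;
\item the false equation $a_1=1$, if $(p,q)$ is rejecting.
\end{itemize}
We call $(g,h)\in P^2$ \emph{admissible} if
\begin{equation}\label{eq:grid}
g[2]=h[1],\qquad \vf(g)=\vf(h),
\end{equation}
and
\begin{equation}\label{eq:rules}
\vf_p(g)\Rightarrow\big(\vf_q(h)\Rightarrow R_{p,q}\big)
\qquad\text{for all $p,q\in Q$.}
\end{equation}
If $g$ and $h$ have labels $p$ and $q$, then \eqref{eq:rules} is equivalent to the single condition $R_{p,q}$.
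Two applications of Lemma \ref{lem:lift} show that
\[
A=\{x\in P\mid (x[1],x[2])\text{ is admissible}\}
\]
is algebraic.
Let $S$, $D_W$ and $D_K$ be given by Proposition \ref{prop:self} for this set $A$.
Finally, we call $x\in P$ \emph{initial} if $x$ is on, $x[1]$ reads $x[m]$, and $x[2]$ has label $\rmk$.
This is an algebraic condition too.
Neither it nor $S$ depends on $n$.

\begin{lem}\label{lem:reject}
If $n\in J$, then no initial element $x\in D_W$ satisfies $x[m]=e_1(n)$.
\end{lem}

\begin{proof}
Suppose that $x$ is such an element.
We claim that for every $t\ge 1$ there are $g_0,\dots,g_t\in D_W$ whose labels form row $t$, such that $g_0[m]=e_{t+1}$ and all pairs $(g_i,g_{i+1})$ are admissible.
For $t=1$ we take $x[1]$ and $x[2]$, using Proposition \ref{prop:self}(i) and \eqref{eq:reads}.

Assume the claim for $t$.
Row $t$ has a running pair, so some $g_i$ is on, and then all of them are on by \eqref{eq:grid}.
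Consider the $t+2$ elements
\[
g_0[1],\quad g_0[2]=g_1[1],\quad\dots,\quad g_{t-1}[2]=g_t[1],\quad g_t[2].
\]
By Proposition \ref{prop:self}(i), they lie in $D_W$, and consecutive ones form admissible pairs because $g_i\in A$.
By \eqref{eq:rules}, the first of them reads $e_{t+1}$, and the others have the labels prescribed by row $t+1$.
In view of \eqref{eq:reads}, this proves the claim for $t+1$.

Some row has a rejecting pair, and so \eqref{eq:rules} gives $a_1=1$, which is false.
\end{proof}

\begin{lem}\label{lem:accept}
If $n\in I$, then some initial element $x\in D_K$ satisfies $x[m]=e_1(n)$.
\end{lem}

\begin{proof}
Choose $s\ge 1$ such that row $s$ has no running pair.
We define $g_{t,i}\in\sigma(K^m)\le K$ for $0\le i\le t\le s+2$, by downward induction on $t$, by prescribing its components:
\begin{itemize}
\item $g_{t,i}[1]=g_{t+1,i}$ and $g_{t,i}[2]=g_{t+1,i+1}$, if $t\le s+1$;
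\item $g_{t,i}$ is off if $t=s$, and on otherwise;
\item the labels of $g_{t,0},\dots,g_{t,t}$ form row $t$, if $t\ge 1$;
\item $g_{t,0}[m]=e_{t+1}$, and all components not yet specified are trivial.
\end{itemize}
Let $1\le t\le s+1$.
Each pair $(g_{t,i},g_{t,i+1})$ satisfies \eqref{eq:grid}.
If its labels are $p$ and $q$, then it satisfies the first three conditions of $R_{p,q}$ by \eqref{eq:reads} and the definition of the rows, the fourth by the choice of $s$, and the fifth does not occur.
Hence it is admissible, and consequently $g_{t,i}\in A$ for $0\le t\le s$.

By Proposition \ref{prop:self}(ii), the elements $g_{s,i}$ lie in $D_K$, since they are off.
The same result then gives $g_{t,i}\in D_K$ for $t=s-1,\dots,0$ in turn.
The element $x=g_{0,0}$ is initial and satisfies $x[m]=e_1$.
\end{proof}

These two lemmas yield the first assertion of Theorem B.

\begin{thm}\label{thm:system}
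There are words $w_1,\dots,w_\ell$ in one unknown $\gamma$ with coefficients in $K$, and elements $g_{l,n}\in K$ computable from $n$, such that the system $w_l(\gamma)=g_{l,n}$, $1\le l\le\ell$, has a solution in $K$ if $n\in I$, and has none in $W$ if $n\in J$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:lift}, the set
\[
Z=\{\gamma\in P\mid (\gamma[1],\dots,\gamma[r+3])\in S\text{ and $\gamma[1]$ is initial}\}
\]
is defined by finitely many equations in $\gamma$, with right-hand side $1$.
We add to them the $r$ equations
\[
\sigma_1(\sigma_m(a_j))^{\gamma}=\sigma_1\big(\sigma_m(a_j^{e_1(n)})\big),
\qquad j=1,\dots,r.
\]
Only the right-hand sides depend on $n$, and they are computable.
If $\gamma\in Z$, then the left-hand side is $\sigma_1(\sigma_m(a_j^{\gamma[1][m]}))$, by \eqref{eq:conj}.
Since $C_W(K)=1$, the new equations then say exactly that $\gamma[1][m]=e_1(n)$.

If $n\in J$, there is no solution in $W$, by Lemma \ref{lem:reject}.
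If $n\in I$, take $x$ as in Lemma \ref{lem:accept} and extend it to $(x,y,z,\vc)\in S\cap K^{r+3}$.
Then $\gamma=\sigma(x,y,z,\vc)$ is a solution in $K$.
\end{proof}

In order to merge the equations into one, we make their values have disjoint supports.
Together with Theorem \ref{thm:system}, the next proposition gives the second assertion of Theorem B.

\begin{prop}\label{prop:single}
Assume that $K\le\Aut T$, and let $w_1(x,\va),\dots,w_\ell(x,\va)$ be words.
Then there are a word $w(x)$ with coefficients in $K$ and a computable map $(g_1,\dots,g_\ell)\mapsto g$ from $K^\ell$ to $K$ such that:
\begin{enumerate}
\item if the system $w_l(x,\va)=g_l$, $1\le l\le\ell$, has a solution in $K$, then so does the equation $w(x)=g$;
\item if $w(x)=g$ has a solution in $\Aut T$, then so does that system.
\end{enumerate}
\end{prop}

\begin{proof}
For a vertex $u$ and $h\in\Aut T$, put $\tau^u_{ij}(h)=[[h,u*a_i],u*a_j]$.
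We have $[h,u*a_i]=(u*a_i^{-1})^h(u*a_i)$, and if $h$ moves $u$ then the first factor centralizes $u*W$.
Together with \eqref{eq:erase}, this gives
\begin{equation}\label{eq:tau}
\tau^u_{ij}(h)=
\begin{cases}
u*[a_i,a_j], & \text{if $h$ moves $u$,}\\
u*[[h_u,a_i],a_j], & \text{if $h$ fixes $u$.}
\end{cases}
\end{equation}

Let $M=r^2(\ell+|X|-1)$.
By Lemma \ref{lem:basic}(iii), there is a vertex $v'$ with $M$ distinct images under elements $k'_1,\dots,k'_M$ of $K$.
Let $u$ be a child of $v'$, and consider the $M$ equations
\begin{align}
\tau^{u'}_{ij}(x)&=1, \label{eq:siblings}\\
\tau^{u}_{ij}\big(w_l(x,u*\va)\big)&=u*[[g_l,a_i],a_j], \label{eq:values}
\end{align}
where $u'$ runs over the other children of $v'$, $1\le i,j\le r$ and $1\le l\le\ell$.
By \eqref{eq:tau}, both sides of each equation lie in $v'*W$ for every $x\in\Aut T$.
Conjugate these equations by $k'_1,\dots,k'_M$, respectively, and multiply them together.
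The result has the form $w(x)=g$, with $w$ independent of $g_1,\dots,g_\ell$.
Since the factors have disjoint supports, it has the same solutions in $\Aut T$ as \eqref{eq:siblings} and \eqref{eq:values}.

If $h\in K$ solves the original system, then $u*h$ solves \eqref{eq:siblings} and \eqref{eq:values}.
This proves (i).
Conversely, let $x\in\Aut T$ solve these equations.
The group $K$ is not abelian, because $C_W(K)=1$.
So \eqref{eq:tau} and \eqref{eq:siblings} show that $x$ fixes every child of $v'$ other than $u$, and hence it fixes $u$ as well.
Now \eqref{eq:values} reads
\[
[[w_l(x_u,\va),a_i],a_j]=[[g_l,a_i],a_j]
\qquad\text{for all $i,j,l$.}
\]
If $[h,a_j]=[h',a_j]$ for all $j$, then $h'h^{-1}$ centralizes $K$, and so $h=h'$.
Applying this twice, we get $w_l(x_u,\va)=g_l$ for all $l$, which proves (ii).
\end{proof}

Recall that there are disjoint recursively enumerable sets $I$ and $J$ which are \emph{recursively inseparable}: no recursive set contains $I$ and is disjoint from $J$ (see \cite[Chapter 7]{Rog}).

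\begin{cor}\label{cor:main}
Let $K\le\Aut T$ be a finitely generated branching group.
Then there is a word $w(x)$ with coefficients in $K$ such that, whenever $K\le H\le\Aut T$, no algorithm decides for $g\in K$ whether $w(x)=g$ has a solution in $H$.
\end{cor}

\begin{proof}
Let $w(x)=g_n$ be the equations given by Theorem B for recursively inseparable $I$ and $J$.
The set of all $n$ for which there is a solution in $H$ contains $I$ and is disjoint from $J$.
\end{proof}

Theorem A follows, since a branching subgroup of finite index in a finitely generated group is finitely generated.

\section{GGS-groups and finite quotients}\label{sec:ggs}

It remains to establish Theorems C and D.
For $G\le\Aut T$, we write $\st_G(v)$ and $\st_G(n)$ for the stabilizers of a vertex $v$ and of the $n$th level, and $\psi_v\colon\st_G(v)\to\Aut T$ for the section map.
The group $G$ is fractal if $\psi_v(\st_G(v))=G$ for all $v$.
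In that case, $\psi_v(\st_N(v))$ is normal in $G$ whenever $N$ is.

\begin{lem}\label{lem:fg}
Let $G\le\Aut T$ be finitely generated, and let $N$ be a branching subgroup which is the normal closure in $G$ of a finite set.
Suppose that, for some $n\ge 1$ and every vertex $v$ of level $n$, the group $H_v=\psi_v(\st_N(v))$ is a subgroup of finite index of $G$.
Then the conclusion of Theorem A holds for $G$.
\end{lem}

\begin{proof}
Since $H_v$ has finite index in $G$, there is a finite set $Y_v\subseteq\st_N(v)$ whose sections at $v$ generate $H_v$, and a finite set $F_v\subseteq N$ whose $H_v$-conjugates generate $N$.
Let $K\le N$ be generated by all the sets $Y_v$ and $v*F_v$.
By \eqref{eq:erase}, $K$ contains $v*N$, and hence $v*K$, for every $v$ of level $n$.
Thus $K$ is a finitely generated branching group on the tree over the alphabet $X^n$.
The group $G$ acts faithfully on that tree, and Corollary \ref{cor:main} applies.
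\end{proof}

Let $p$ be an odd prime.
The GGS-group with non-zero defining vector $(e_1,\dots,e_{p-1})\in\mathbb F_p^{p-1}$ is generated by a rooted $p$-cycle $a$ and by the element $b$ which fixes the first level and has sections $(a^{e_1},\dots,a^{e_{p-1}},b)$.
It is fractal.
The following is Theorem C.

\begin{thm}
The conclusion of Theorem A holds for all GGS-groups and for the Basilica group.
\end{thm}

\begin{proof}
A GGS-group with non-constant defining vector is regular branch \cite[Proposition 2.3]{FGU}, so let $G$ be the one with vector $(1,\dots,1)$.
Let $L$ be the normal closure of $ba^{-1}$, and put $N=L'$.
We use the following facts from \cite[Lemma 3.1 and Proposition 3.4]{FGU}.
The subgroup $N$ is branching, it fixes the first level, and $\psi_x(N)\le L$ for all $x\in X$.
Moreover, $G/N\cong C_p\ltimes\Z[\zeta]$, where a generator of $C_p$ acts as multiplication by a primitive $p$th root of unity $\zeta$, and $L/N$ corresponds to $\Z[\zeta]$.

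Since $G/N$ is finitely presented, $N$ is the normal closure of a finite set.
The subgroup $H=\psi_x(N)$ does not depend on $x$, as one sees by conjugating with $a$.
It is normal in $G$, and $N\le H\le L$.
If $H=N$, then $N$ would fix every level, by induction, which is impossible.
So $H/N$ is a non-zero ideal of $\Z[\zeta]$, and $H$ has finite index in $G$.
Now Lemma \ref{lem:fg} applies with $n=1$.

The Basilica group $G$ acts on the binary tree and is generated by $a=(1,b)$ and $b=(1,a)\varepsilon$, where $\varepsilon$ is the rooted transposition.
It is fractal, and $G'$ is branching \cite{GZ}.
Also, $G'$ is the normal closure of $[a,b]$.
We have
\[
[a,b]=(b^a,b^{-1})
\qquad\text{and}\qquad
b^2=(a,a).
\]
Hence, for either letter $x$, the normal subgroup $\psi_x(G')$ contains $b$, and therefore also $[a,b]$ and $b^2$.
The sections of these two elements at either letter generate $G$.
Thus Lemma \ref{lem:fg} applies with $N=G'$ and $n=2$.
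\end{proof}

We finish with Theorem D.
A subgroup $G$ of $\Aut T$ has the congruence subgroup property if every subgroup of finite index contains some $\st_G(n)$.
This holds for the Grigorchuk group \cite{Gri00} and for GGS-groups with non-constant defining vector \cite[Theorem A]{FGU}.
These groups are generated by finite automata, so the next result applies to them.

\begin{thm}
Let $G$ be a regular branch group generated by finitely many finite-state automorphisms, and assume that $G$ has the congruence subgroup property.
Then there is a word $w(x)$ with coefficients in $G$ such that:
\begin{enumerate}
\item no algorithm decides, given $g\in G$, whether $w(x)=g$ has a solution in every finite quotient of $G$;
\item for some $g\in G$, the equation $w(x)=g$ has a solution in every finite quotient of $G$, but none in $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $w(x)=g_n$ be the equations given by Theorem B for a branching subgroup of finite index and for recursively inseparable $I$ and $J$.
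Let $Y$ be the set of all $n$ for which there is a solution in $G$, and $\widehat Y$ the set of all $n$ for which there is one in every finite quotient.
Then $I\subseteq Y\subseteq\widehat Y$.
If $n\in\widehat Y$, then there is a solution modulo every level stabilizer, and so, by compactness, one in $\Aut T$.
Hence $\widehat Y\cap J=\emptyset$, and $\widehat Y$ is not recursive.
This proves (i).

As $G$ is generated by finite automata, it has solvable word problem and its quotients $G/\st_G(k)$ can be computed.
The first fact shows that $Y$ is recursively enumerable.
By the congruence subgroup property, $n\notin\widehat Y$ if and only if there is no solution in some $G/\st_G(k)$.
So the complement of $\widehat Y$ is recursively enumerable as well.
If $Y=\widehat Y$, this set would be recursive.
Consequently there exists $n\in\widehat Y\smallsetminus Y$, and $g=g_n$ satisfies (ii).
\end{proof}

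\end{document}
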